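# Classification of bubbling for the equivariant Landau–Lifshitz flow, with or without damping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $k$-equivariant solutions of the energy critical Landau–Lifshitz flow from $\mathbb R^2$ to $\mathbb S^2$ with smooth data of arbitrary energy. All coefficients $\rho_1\in\mathbb R$, $\rho_2\ge0$ are allowed, including the Schrödinger map flow. For $k\ge3$ we show that every solution converges, up to a free wave, to an explicit tower of harmonic maps. The tower is determined by the number of bubbles, one scale and one angle, and its concentration exponents do not depend on the coefficients. For $k=1$ we show that no solution forms more than one bubble, in finite or in infinite time.

## 1. Introduction

### 1.1. Setting of the problem

The Landau–Lifshitz equation for a map $u:[0,T)\times\mathbb R^2\to\mathbb S^2$ is
$$u_t=\rho_1\,u\wedge\Delta u-\rho_2\,u\wedge(u\wedge\Delta u),\qquad \rho_1\in\mathbb R,\quad\rho_2\ge0.\tag{1.1}$$
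We assume $\rho:=\rho_2+i\rho_1\ne0$ and rescale time so that $\rho=e^{i\phi}$, $|\phi|\le\pi/2$. The case $\phi=0$ is the harmonic map heat flow, and $\phi=\pm\pi/2$ is the Schrödinger map flow. With $\tau=\Delta u+|\nabla u|^2u$, the energy $E=\frac12\int|\nabla u|^2$ satisfies
$$\frac{dE}{dt}=-\rho_2\int_{\mathbb R^2}|\tau|^2.\tag{1.2}$$

Throughout, a *solution* has $\nabla u\in C([0,T);H^s)$ for every $s$. By the classical local theory ([SSB, Mc] for $\rho_2=0$, parabolic theory for $\rho_2>0$), data with $\nabla u_0\in\bigcap_sH^s$ generate a unique maximal solution. Its lifespan $T$ is finite only if $\|\nabla u(t)\|_{H^2}$ is unbounded.

Identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$ and fix an integer $k\ge1$. A map is $k$-equivariant if $u=(e^{ik\theta}W,z)$ in polar coordinates, where the profile $v=(W,z)$ depends only on $x=\log r$. Then
$$E=\pi\int_{\mathbb R}\big(|v_x|^2+k^2|W|^2\big)\,dx,$$
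and $v$ tends to a pole as $x\to\pm\infty$. The reflection $z\mapsto-z$ changes $\rho$ into $\bar\rho$, so we may assume $v(+\infty)=e_3$. The nonconstant stationary profiles are the bubbles
$$Q^\iota_{\lambda,\alpha}(x)=\Big(e^{i\alpha}\operatorname{sech}k(x-\log\lambda),\ \iota\tanh k(x-\log\lambda)\Big),\qquad\iota=\pm1,$$
each of energy $4\pi k$.

### 1.2. Related geometric flows

For $k=1$ and $\rho_2>0$, Xu and Zhao [XZ] constructed solutions that blow up by concentrating one bubble, at a rate independent of the coefficients. See also the formal analysis in [BW] and the construction without symmetry in [WZZ]. For Schrödinger maps, one-bubble blowup was constructed in [MRR, P, JXYZ], and infinite-time bubble towers were constructed by Yin [Y].

For Schrödinger maps, equivariant solutions of energy below $4\pi$ scatter [BIKT]. The dynamics near a single bubble is described in [GKT, GNT] for $k\ge3$, in [BPT] for $k=2$, and in [BT] for $k=1$. The paper [GNT] also covers $\rho_2>0$. Without symmetry, scattering can fail below $4\pi$ [CH, We].

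Classification at arbitrary energy is available for the heat flow of corotational maps, for which $W$ is real and (1.1) becomes a scalar parabolic equation. Jendrej and Lawrie [JL] proved a bubble decomposition. Kim and Merle [KM] then found the asymptotics of all scales for $k\ge3$; this is the closest predecessor of our first theorem. For $k=2$ see [JK]. For $k=1$, van der Hout [vdH] excluded finite-time bubble trees on the disk using the maximum principle, and we also recall a later treatment by K. Kim. The corotational class is not invariant when $\rho_1\neq0$, and (1.2) gives no information when $\rho_2=0$.

### 1.3. Statement of the results

Let $\Delta_k=\partial_r^2+r^{-1}\partial_r-k^2r^{-2}$. A *free wave* is $W_{\rm lin}(t)=e^{i\rho_1t\Delta_k}W_+$ with $W_+\in H^1(\mathbb R,dx)$ if $\rho_2=0$, and $W_{\rm lin}=0$ if $\rho_2>0$. The $H^1(\mathbb R,dx)$ norm of a profile controls the $\dot H^1(\mathbb R^2)$ norm of the map. For $k\ge3$ set
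$$c_k=\frac{4k^2}{\pi}\sin\frac\pi k,\qquad\beta_j=\frac12\Big(\frac k{k-2}\Big)^{j-1}-\frac12,\qquad C_1=1,\quad C_j=\Big(\frac{\beta_jC_{j-1}^k}{c_k}\Big)^{\frac1{k-2}}.$$

**Theorem 1.1 (Universal asymptotics for $k\ge3$).** *Let $k\ge3$ and $|\phi|\le\pi/2$. Every maximal $k$-equivariant solution of (1.1) with $v(+\infty)=e_3$ is global. There exist an integer $N\ge0$, numbers $\lambda_\infty>0$ and $\alpha_\infty\in\mathbb R$, and a free wave $W_{\rm lin}$ such that*
$$\Big\|v(t)-e_3-(W_{\rm lin}(t),0)-\sum_{j=1}^N\big(Q^{\iota_j}_{\lambda_j(t),\alpha_j}-\iota_je_3\big)\Big\|_{H^1(\mathbb R)}\to0\quad\text{as }t\to\infty,\tag{1.3}$$
*where $\iota_j=(-1)^{j-1}$ and*
$$\lambda_j(t)=C_j\lambda_\infty\Big(\frac{\lambda_\infty^2}{t}\Big)^{\beta_j},\qquad\alpha_j=\begin{cases}\alpha_\infty,&j\text{ odd},\\ \alpha_\infty+\pi-\phi,&j\text{ even}.\end{cases}\tag{1.4}$$

**Theorem 1.2 (No bubble trees for $k=1$).** *Let $k=1$ and $|\phi|\le\pi/2$. Let $u$ be a maximal equivariant solution with $v(+\infty)=e_3$.*

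*(i) If $T<\infty$, there are a finite energy profile $v^*$, a sign $\iota$ and parameters $\lambda(t)=o(\sqrt{T-t})$, $\alpha(t)$ such that*
$$v(t)-v^*-\big(Q^\iota_{\lambda(t),\alpha(t)}-\iota e_3\big)\to0\quad\text{in }H^1(\mathbb R).$$

*(ii) If $T=\infty$ and $v(-\infty)=e_3$, then $v(t)-e_3-(W_{\rm lin}(t),0)\to0$ in $H^1(\mathbb R)$ for some free wave.*

*(iii) If $T=\infty$ and $v(-\infty)=-e_3$, then $v(t)-Q^+_{\lambda(t),\alpha(t)}-(W_{\rm lin}(t),0)\to0$ in $H^1(\mathbb R)$ for some free wave and some parameters with $\lambda(t)=o(\sqrt t)$.*

**Comments on the results.**

1. *On the role of the coefficients.* The scales in (1.4) do not depend on $\phi$. The coefficients enter the tower only through the angle $\pi-\phi$ between consecutive bubbles. This angle is $\pi$ for the heat flow and a right angle for Schrödinger maps. Thus the rates of [KM] hold for the whole family (1.1), including its Hamiltonian endpoint.

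2. *On the case $k=1$.* Every singularity consists of one bubble, as in the examples of [XZ, MRR, P]. Every global solution of degree zero scatters, whatever its energy.

3. *On what is not proved.* We do not classify the case $k=2$, determine the rates for $k=1$, or prove that each $N$ occurs. The qualitative decomposition in Proposition 4.2 is an intermediate step. The content of the theorems is the rigidity of its parameters.

**Notations.** We write $\partial=\partial_x$. Unlabelled norms and integrals are taken on $\mathbb R$ with respect to $dx$. Implicit constants depend on $k$, $\rho$ and $E(u_0)$, and from Section 4 on also on the solution. The symbol $o(1)$ refers to $t\to T$. We fix a smooth $\chi$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$, such that $\varpi=-\chi'$ is even and positive on $(-1,1)$.

### 1.4. Strategy of the proof

*Step 1. A substitute for dissipation.* We need a time-integrable quantity that measures how far $v$ is from being stationary. For $\rho_2>0$ it comes from (1.2). For $\rho_2=0$, equation (1.1) in the variable $x$ is the easy-axis spin chain multiplied by $e^{-2x}$. The chain itself is gauge equivalent to the cubic Schrödinger equation [ZT, NS]. Its conserved quantities are no longer conserved, but a suitable superposition of them is bounded and monotone.

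The use of the Zakharov–Shabat problem to obtain smoothing estimates is modelled on [HKV]. The linear prototype is a bounded increasing function of the dilation generator [S]. For $k=0$, a related virial identity appears in [GK].

*Step 2. Decomposition.* This estimate shows that the radiation is asymptotically linear, and that what remains is a sum of bubbles.

*Step 3. Modulation.* For $k\ge3$ we derive equations for all scales and angles. As in [GNT], the parameters must be corrected by the radiation. We define the correction by an ODE in $x$, which also covers the borderline case $k=3$.

*Step 4. Rigidity.* A Lyapunov function decouples each bubble from the smaller ones. The angle equation is then unstable, and only one regime is compatible with separated scales. For $k=1$, a flux identity excludes a second bubble.

**Structure of the paper.** Section 2 introduces the frame, and Section 3 proves the Morawetz estimate. Section 4 gives the decomposition and Section 5 the modulation equations. Theorems 1.1 and 1.2 are proved in Sections 6 and 7. The appendices contain linear estimates and a continuation criterion.

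## 2. The equivariant flow in a parallel frame

### 2.1. The component equations

We use the gauge of [CSU, BIKT]. Let $e$ be the unit tangent field along $v$ with $e_x=-(e\cdot v_x)v$ and $e(+\infty)=e_1$. The limit exists because the horizontal part of $e_x$ is bounded by $|v_x||W|\in L^1$.

We identify a tangent vector $\xi$ with $\xi\cdot e+i\,\xi\cdot(v\wedge e)$. Then $v\wedge$ becomes multiplication by $i$. The covariant derivatives become $\partial_x$ and $\partial_t+iA$, where $A=e_t\cdot(v\wedge e)$ vanishes at $+\infty$.

Define the tangent fields $p=v_x$, $\eta=e_3-zv$, $\sigma=r^2\tau$ and $\vartheta=v_t$. They satisfy $\|p\|_2+\|\eta\|_2\lesssim1$ and
$$p_x=\sigma-k^2z\eta,\qquad\eta_x=-zp,\qquad z_x=\operatorname{Re}(\bar\eta p),\qquad|\eta|^2=|W|^2=1-z^2,\tag{2.1}$$
$$\vartheta=\rho e^{-2x}\sigma,\quad p_t=\vartheta_x-iAp,\quad\eta_t=-z\vartheta-iA\eta,\quad z_t=\operatorname{Re}(\bar\eta\vartheta),\quad A_x=\operatorname{Im}(\bar\vartheta p).\tag{2.2}$$
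Consequently
$$\sigma_t=\vartheta_{xx}+k^2\big(\eta\operatorname{Re}(\bar\eta\vartheta)-z^2\vartheta\big)-iA\sigma-iA_xp.\tag{2.3}$$
Smoothness of $u$ gives $e^{-x}p,\ e^{-x}\eta,\ A\in L^\infty$, $e^{-x}\sigma\in L^2$ and $\vartheta\in H^1$, locally uniformly in time.

Put $a=\frac12(|p|^2-k^2|\eta|^2)$, $q=\frac12(p+k\eta)$ and $y=p-k\eta$. Then
$$a_x=\operatorname{Re}(\bar\sigma p),\qquad q_x=\tfrac12\sigma-kzq,\qquad y_x=\sigma+kzy.\tag{2.4}$$
The field $y$ vanishes on the bubbles $Q^+$, and $q$ vanishes on the bubbles $Q^-$. If $\rho_2=0$, then $A_x=-\rho_1e^{-2x}a_x$.

The last identity in (2.4) gives, for any $\mathbb R^3$-valued field $Z$,
$$e^{2x}Z\cdot v_t=\partial_x(Z\cdot\rho y)-\big(Z_x+kzZ-(Z\cdot v)v_x\big)\cdot\rho y.\tag{2.5}$$
Here $\rho y$ is the tangent vector $\rho_2y+\rho_1v\wedge y$.

### 2.2. The radiation variable

Set
$$\zeta=(2+\partial)^{-1}\sigma,\qquad m=p-\zeta=(2+\partial)^{-1}(2p-k^2z\eta),\qquad Y^\pm=m\pm k\eta.$$
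Then $\zeta$ is bounded in $L^2$, while $m$, $\eta$ and $Y^\pm$ are bounded in $H^1$. Moreover
$$m_x=2\zeta-k^2z\eta,\qquad Y^\pm_x=\mp kzY^\pm+(2\mp kz)\zeta,\qquad y=Y^-+\zeta.\tag{2.6}$$
Define
$$n(t)=\|e^{-x}\zeta\|_{H^{1/3}}\ \text{ if }\rho_2=0,\qquad n(t)=\|e^{-x}\zeta\|_{H^1}\ \text{ if }\rho_2>0.$$
The integral $\int n^2dt$ is scale invariant.

We have $e^{-x}\sigma=(3+\partial)(e^{-x}\zeta)$, and the frame has its derivative bounded in $L^2$. By duality,
$$\Big|\int Z\cdot v_t\,dx\Big|\lesssim n\,\|e^{-x}Z\|_{H^1}.\tag{2.7}$$

## 3. The Morawetz estimate

**Proposition 3.1.** *For every $k\ge1$ and every equivariant solution, $\int_0^Tn(t)^2\,dt\lesssim1$.*

**Proof.** For $\rho_2>0$ this is (1.2). Let $\rho_2=0$. Reversing time on compact intervals if necessary, we take $\rho=i$. A tilde denotes multiplication by $e^{-x}$. We must bound $\int\|\tilde\sigma\|_{H^{-2/3}}^2dt$.

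*Step 1. The functional.* The operators $(\kappa\pm\partial)^{-1}$ have norm $O(\kappa^{-1/2})$ from $L^2$ to $L^\infty$ and from $L^1$ to $L^2$. For $\kappa\ge\kappa_0(k,E)$, the contraction principle therefore gives $\mu,\nu\in H^1$, depending smoothly on $q\in L^2$, with
$$(\kappa+\partial)\mu=q+\bar q\mu^2,\qquad(\kappa-\partial)\nu=\bar q+q\nu^2,\qquad\|\mu\|_\infty+\|\nu\|_\infty\lesssim\kappa^{-1/2}.$$
Define
$$F_\kappa=\int\bar q\mu,\qquad g=\frac\nu{1-\mu\nu},\qquad h=\frac\mu{1-\mu\nu},\qquad\gamma=\frac{1+\mu\nu}{1-\mu\nu}.$$
Direct differentiation gives
$$g_x=\kappa g-\bar q\gamma,\qquad h_x=-\kappa h+q\gamma,\qquad\gamma_x=2(qg-\bar qh),\qquad\gamma^2-4gh=1.\tag{3.1}$$
A variation of $q$ produces $(\kappa+\partial-2\bar q\mu)\delta\mu=\delta q+\mu^2\delta\bar q$. Also $(\kappa-\partial-2\bar q\mu)g=\bar q$. Hence $\delta F_\kappa=\int(g\,\delta q+h\,\delta\bar q)$.

The equation for $\mu$ also gives
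$$F_\kappa=\int\frac{|\hat q(\xi)|^2}{\kappa+i\xi}\,d\xi+O(\kappa^{-2}),\qquad\text{so}\qquad\int_{\kappa_0}^\infty|\operatorname{Im}F_\kappa|\,d\kappa\lesssim1.\tag{3.2}$$

*Step 2. The time derivative.* By (2.2), $q_t=\frac12(\partial-kz)\vartheta-iAq$. The terms containing $A$ contribute
$$-\frac i2\int A\gamma_x=-\frac i2\int e^{-2x}(\gamma-1)\operatorname{Re}(\bar\sigma p).$$
Integrate the other terms by parts, and use (3.1) and $2q=p+k\eta$. This gives
$$\dot F_\kappa=\frac i2\int e^{-2x}\Big[k\gamma\operatorname{Re}(\bar\sigma\eta)-(\kappa+kz)g\sigma-(\kappa-kz)h\bar\sigma+a_x\Big].\tag{3.3}$$

*Step 3. Completing the square.* Let $c=\kappa^2-k^2$, $\mathbf g=(g,h,\gamma)$ and
$$V=(g_0,h_0,\gamma_0)=\big((\kappa-kz)\bar q,\ (\kappa+kz)q,\ c+2k\operatorname{Re}(\eta\bar q)\big).$$
By (2.1) and (2.4), $V$ solves the linear system in (3.1) with the additional source terms
$$\tfrac12(\kappa-kz)\bar\sigma,\qquad\tfrac12(\kappa+kz)\sigma,\qquad k\operatorname{Re}(\bar\sigma\eta).$$
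The homogeneous system preserves the bilinear form $\langle\mathbf g,V\rangle=\gamma\gamma_0-2(gh_0+hg_0)$. Therefore the bracket in (3.3) equals $\partial_x(\langle\mathbf g,V\rangle+a-c)$.

Put $b=2k\operatorname{Im}(\eta\bar q)$. Since $a=2|q|^2-2k\operatorname{Re}(\eta\bar q)$, we have $\langle V,V\rangle=c^2-2ca-b^2$. Also $\langle\mathbf g,\mathbf g\rangle=1$. For $D=c\,\mathbf g-V=(D_g,D_h,D_\gamma)$ it follows that
$$\langle\mathbf g,V\rangle+a-c=-\frac{\langle D,D\rangle+b^2}{2c}.$$
The first two components of $D$ solve
$$(\kappa+\partial)D_h=qD_\gamma-\tfrac12(\kappa+kz)\sigma,\qquad(\kappa-\partial)D_g=\bar qD_\gamma+\tfrac12(\kappa-kz)\bar\sigma.\tag{3.4}$$

Since $\tilde q$ is bounded, so is $\tilde\mu$. Hence $\tilde D_\gamma,\tilde b\in L^2$, and then $\tilde D_g,\tilde D_h\in L^2$ by (3.4). We may therefore integrate by parts in (3.3), and we obtain the exact identity
$$\dot F_\kappa=-\frac i{2c}\int\big(\tilde D_\gamma^2-4\tilde D_g\tilde D_h+\tilde b^2\big).\tag{3.5}$$

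*Step 4. A lower bound.* Let $\mathsf n_\kappa=\|(\kappa+\partial)^{-1}\tilde\sigma\|_2$ and $\mathfrak d=\|\tilde D_\gamma\|_2$. Writing $\tilde\sigma=(\kappa+\partial)f$, we have $z\tilde\sigma=(\kappa+\partial)(zf)-z_xf$. Thus $\|(\kappa+\partial)^{-1}(z\tilde\sigma)\|_2\lesssim\mathsf n_\kappa$. By (3.4),
$$\tilde D_h=-\frac\kappa2(\kappa+1+\partial)^{-1}\tilde\sigma+\mathrm{err},\qquad\tilde D_g=\frac\kappa2(\kappa-1-\partial)^{-1}\bar{\tilde\sigma}+\mathrm{err},$$
where each error is $O(\mathsf n_\kappa+\kappa^{-1/2}\mathfrak d)$ in $L^2$. Plancherel's theorem gives
$$-4\int\tilde D_g\tilde D_h=\kappa^2\int\frac{|\hat{\tilde\sigma}|^2}{(\kappa+i\xi)^2}\,d\xi+O\big(\kappa\mathsf n_\kappa^2+\kappa^{1/2}\mathsf n_\kappa\mathfrak d+\kappa^{-1}\mathfrak d^2\big).$$

Next, $\operatorname{Im}D_\gamma=c\operatorname{Im}\gamma$, and $|\operatorname{Im}\gamma|\lesssim|\operatorname{Im}(gh)|$ by the last identity in (3.1). With the real number $s=\frac{\kappa-kz}{\kappa+kz}$ we have $c(g-s\bar h)=D_g-s\bar D_h$. Therefore $|\operatorname{Im}D_\gamma|\lesssim|h|(|D_g|+|D_h|)$, and
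$$\operatorname{Re}\int\tilde D_\gamma^2=\mathfrak d^2-2\|\operatorname{Im}\tilde D_\gamma\|_2^2\ge\mathfrak d^2-C\big(\kappa\mathsf n_\kappa^2+\kappa^{-2}\mathfrak d^2\big).$$
After increasing $\kappa_0$, the errors involving $\mathfrak d$ are absorbed by $\mathfrak d^2$. So (3.5) yields
$$-\operatorname{Im}\dot F_\kappa\ge\frac12\int\operatorname{Re}\frac1{(\kappa+i\xi)^2}\,|\hat{\tilde\sigma}|^2\,d\xi-\frac C\kappa\mathsf n_\kappa^2.\tag{3.6}$$

*Step 5. Superposition.* For $K\ge\kappa_0$ let
$$\mathcal M=-\int_K^\infty\big(1-(K/\kappa)^{1/3}\big)\operatorname{Im}F_\kappa\,d\kappa.$$
By (3.2), $|\mathcal M|\lesssim1$. Integration by parts in $\kappa$ gives
$$\int_K^\infty\big(1-(K/\kappa)^{1/3}\big)\operatorname{Re}\frac1{(\kappa+i\xi)^2}\,d\kappa=\frac13\int_K^\infty\frac{(K/\kappa)^{1/3}}{\kappa^2+\xi^2}\,d\kappa.$$
Choose $K\ge12C$. Integrating (3.6) in $\kappa$ and $t$, we get
$$\mathcal M(t_2)-\mathcal M(t_1)\ge\frac1{12}\int_{t_1}^{t_2}\!\!\int_K^\infty(K/\kappa)^{1/3}\mathsf n_\kappa^2\,d\kappa\,dt\gtrsim\int_{t_1}^{t_2}\|\tilde\sigma\|_{H^{-2/3}}^2\,dt.\qquad\square$$

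From now on we write $\delta(s)=(\int_s^Tn^2dt)^{1/2}$. It tends to $0$ as $s\to T$.

## 4. Decomposition of the solution

### 4.1. The radiation

**Lemma 4.1.** *If $T<\infty$, then $\zeta(t)$ converges in $L^2$. If $T=\infty$, there is a free wave such that*
$$\|\zeta-\partial_xW_{\rm lin}\|_2+\|W_{\rm lin}\|_{L^2\cap L^\infty}\to0.$$
*In the latter case $\|\zeta\|_{L^2(-\infty,\frac12\log t+L)}\to0$ for every $L$.*

**Proof.** *Step 1. The connection.* We claim that
$$A=A_0+A_1,\qquad\|e^{x/2}A_0\|_2\lesssim n^{3/2},\qquad\|e^xA_1\|_2\lesssim n.\tag{4.1}$$
If $\rho_2>0$, then $\|e^xA_x\|_1\lesssim n$, and we take $A_0=0$. If $\rho_2=0$, then
$$\rho_1A=-e^{-2x}a+2\int_x^\infty e^{-2x'}a\,dx',\qquad a=\tfrac12|\zeta|^2+\operatorname{Re}(\bar\zeta m)+\tfrac12\operatorname{Re}(Y^+\overline{Y^-}).\tag{4.2}$$
By (2.6), $|(Y^+\overline{Y^-})_x|\lesssim|\zeta|$. Integrating from $-\infty$ gives $\|e^{-x}Y^+\overline{Y^-}\|_2\lesssim n$. So the last two terms of $a$ produce $A_1$. The first term produces $A_0$, because $H^{1/3}\subset L^6$ and
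$$\|e^{-3x/4}\zeta\|_4^2\le\|e^{-x}\zeta\|_6^{3/2}\|\zeta\|_2^{1/2}\lesssim n^{3/2}.$$

*Step 2. The equation for $\zeta$.* Apply $\mathcal R=(2+\partial)^{-1}$ to (2.3), and use $\vartheta=\rho(4+\partial)(e^{-2x}\zeta)$. This gives
$$\zeta_t=\rho\,\partial(e^{-2x}\zeta_x)+\rho(8\mathcal R-4)(e^{-2x}\zeta)+k^2\mathcal R\big(\eta\operatorname{Re}(\bar\eta\vartheta)-z^2\vartheta\big)-iA\zeta-i\mathcal R(A_xm).$$
View $\psi=e^{-x}\zeta$ as a function of $r$. Since $\partial(e^{-2x}\zeta_x)=r\Delta_1\psi$, the equation can be written as
$$\psi_t=\rho\Delta_{k+1}\psi+e^{-x}(f_1+f_2),\qquad\|e^xf_1\|_2\lesssim n,\qquad\|e^{x/2}f_2\|_1\lesssim n^{3/2}.\tag{4.3}$$

To check these bounds, note that $e^x\mathcal Re^{-x}=(1+\partial)^{-1}$ maps $H^{-1}$ and $L^1$ into $L^2$. Bounded functions with derivative in $L^2$ are multipliers on $H^{-1}$. Hence the lower order terms without $A$ belong to $f_1$, as does the difference between $\Delta_1$ and $\Delta_{k+1}$.

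For the remaining terms write $\mathcal R(A_xm)=\partial\mathcal R(Am)-\mathcal R(Am_x)$. Its $A_1$ part belongs to $f_1$. Its $A_0$ part and $A_0\zeta$ belong to $f_2$, by Cauchy–Schwarz. Finally,
$$\|e^{x/2}A_1\zeta\|_1\le\|e^xA_1\|_2\|e^{-x/2}\zeta\|_2\lesssim n^{3/2}.$$

*Step 3. Convergence.* Let $U(t)=e^{\rho t\Delta_{k+1}}$. Duhamel's formula and the dual form of Lemma A.1 give
$$\|\psi(t)-U(t-s)\psi(s)\|_{L^2(rdr)}\lesssim\delta(s)+\delta(s)^{3/2},\qquad s<t<T.$$
So $\psi(t)$ converges if $T<\infty$. It tends to $0$ if $T=\infty$ and $\rho_2>0$. In the remaining case $U(-t)\psi(t)$ has a limit $\psi_+$.

In that case solve $(\partial_x-k)W_+=r\psi_+$ in $H^1$. The operator $\partial_r-k/r$ intertwines $\Delta_k$ and $\Delta_{k+1}$, so $rU(t)\psi_+=(\partial_x-k)W_{\rm lin}$. By density and dispersive decay, both $\|W_{\rm lin}/r\|_{L^2(rdr)}$ and the mass of $U(t)\psi_+$ in $r\le e^L\sqrt t$ tend to zero. Since $W_{\rm lin}$ is bounded in $H^1$, it also tends to zero in $L^\infty$. $\square$

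### 4.2. The bubbles

Set $X(t)=\frac12\log t$ if $T=\infty$, and $X(t)=\frac12\log(T-t)$ if $T<\infty$. For $z>-1$ let $w=W/(1+z)$ be the stereographic coordinate. In this coordinate,
$$Q^+_{\lambda,\alpha}:\ w=\lambda^ke^{i\alpha}e^{-kx},\qquad Q^-_{\lambda,\alpha}:\ w=\lambda^{-k}e^{i\alpha}e^{kx}.\tag{4.4}$$

**Proposition 4.2.** *Let $k\ge1$. There are $N\ge0$, alternating signs $\iota_j$, and $C^1$ parameters $\lambda_j=e^{\ell_j}$, $\alpha_j$, defined for $t$ near $T$, such that*
$$\Big\|v(t)-v^{\rm rad}(t)-\sum_{j=1}^N\big(Q^{\iota_j}_{\lambda_j,\alpha_j}-\iota_je_3\big)\Big\|_{H^1}\to0,\qquad\frac{\lambda_{j+1}}{\lambda_j}\to0,\qquad X-\ell_1\to\infty.\tag{4.5}$$
*If $T=\infty$, then $v^{\rm rad}=e_3+(W_{\rm lin},0)$ and $\iota_1=1$. If $T<\infty$, then $v^{\rm rad}=v^*$ is a fixed finite energy profile with $v^*(-\infty)=\iota_1e_3$. Moreover*
$$|\lambda_j'|+\lambda_j|\alpha_j'|\lesssim n,\tag{4.6}$$
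*and, if $\iota_j=1$,*
$$|v-Q^+_{\lambda_j,\alpha_j}|(\ell_j)\lesssim\int_{|x-\ell_j|\le1}|y|.\tag{4.7}$$

**Proof.** *Step 1. Two estimates.* By (2.1) and (2.6),
$$\partial_x\operatorname{Re}(\bar\eta m)=-z(|m|^2+k^2|\eta|^2)+\operatorname{Re}\big(\bar\zeta(2\eta-zm)\big).\tag{4.8}$$
On any interval $J$ where $|z|\ge\frac12$, this implies
$$\int_J(|m|^2+|\eta|^2)\lesssim\|\zeta\|_{L^2(J)}+\max_{\partial J}|\eta|.\tag{4.9}$$
Let $z_\varpi=\varpi*z$. By (2.7),
$$|z_\varpi(t,x)-z_\varpi(s,x)|\lesssim e^{-x}\sqrt{t-s}\;\delta(s).\tag{4.10}$$
Since $z$ is uniformly Hölder continuous, $z(x)$ is close to $\pm1$ whenever $z_\varpi(x)$ is.

*Step 2. The region $x\ge X$.* Suppose $T=\infty$. In (4.10), let first $t\to\infty$ and then $s\to\infty$. We find that $z\to1$ uniformly on $[X-L,\infty)$, for every $L$.

Integrate (4.8) over $[X,\infty)$. Replace $\zeta$ by $\partial_xW_{\rm lin}$ and integrate that term by parts. By Lemma 4.1, $m$ and $\eta$ tend to $0$ in $L^2(X,\infty)$. The frame then tends uniformly to $(e_1,e_2)$ on this interval. Since $p=m+\zeta$, we conclude that $v-v^{\rm rad}\to0$ in $H^1(X,\infty)$.

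Suppose $T<\infty$. By (2.7) and the energy bound, $v(t)$ converges locally uniformly to a finite energy profile $v^*$. By (4.10), $z_\varpi(t)-z^*_\varpi\to0$ uniformly on $[X-L,\infty)$.

It follows from (4.9) and the convergence of $\zeta$ that the energy of $v(t)$ on $[X,-L]\cup[L,\infty)$ is small, when $L$ is large and $t$ is near $T$. On $[-L,L]$, both $m$ and the frame are precompact in $C^0$, and $\zeta$ converges in $L^2$. So $v_x$ is precompact in $L^2(-L,L)$. Again $v-v^{\rm rad}\to0$ in $H^1(X,\infty)$.

In both cases, $z$ tends uniformly to a fixed sign $\iota_1$ on $[X-L,X+L]$. Also $v^{\rm rad}-\iota_1e_3\to0$ in $H^1(-\infty,X)$.

*Step 3. The region $x\le X$.* By Lemma 4.1, $\zeta\to0$ in $L^2(-\infty,X+L)$. Take any sequence of times tending to $T$, and translate in $x$ by points lying below $X$. Along a subsequence, the translates converge in $H^1_{\rm loc}$ to a finite energy profile with $m=p$ and $Y_x^\pm=\mp kzY^\pm$.

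For this limit, $Y^+\overline{Y^-}$ is constant and integrable, hence zero. So one of $Y^\pm$ vanishes identically, and $v_x=\pm k(e_3-zv)$. The limit is therefore a pole or a bubble.

Each point with $|z|\le\frac12$ thus lies near the center of a bubble. We extract such bubbles successively; the energy bound stops the process. This gives mutually diverging centers, all diverging from $X$, such that $\{x\le X:|z|\le\frac12\}$ stays within a bounded distance of them.

Outside the $L$-neighbourhoods of the centers, (4.9) bounds the energy by $O(e^{-kL})+o(1)$. The sign of $z$ is constant between consecutive neighbourhoods, so the signs $\iota_j$ alternate. This proves (4.5) along a subsequence.

The energy of $u(t)$ has a limit, and this limit is $4\pi kN$ plus the constant energy of $v^{\rm rad}$. Hence $N$ does not depend on the sequence. Choosing at each time parameters that almost minimize the quantities in (4.5), we obtain (4.5) as $t\to T$.

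*Step 4. The parameters.* After a reflection, let $\iota_j=1$. Consider
$$\Psi(t,\ell)=\int\varpi(x-\ell)\,e^{k(x-\ell)}\,w(t,x)\,dx.$$
Near the $j$-th center, $\Psi$ is $C^1$-close in $\ell$ to its value $\lambda^ke^{i\alpha}e^{-k\ell}$ on an exact bubble. So $|\Psi|=1$ has a unique nearby root $\ell_j(t)$, and it is nondegenerate. Define $\alpha_j$ by $e^{i\alpha_j}=\Psi(t,\ell_j)$.

The implicit function theorem shows that these parameters are $C^1$. By (2.7), $|\Psi_t|\lesssim e^{-\ell}n$, which gives (4.6).

Finally, $e^{kx}w-\lambda_j^ke^{i\alpha_j}$ has mean zero against $\varpi(\cdot-\ell_j)$. Its derivative is $e^{kx}(w_x+kw)$, and $|w_x+kw|\lesssim|y|$ near $\ell_j$. This gives (4.7). $\square$

Put $\ell_{N+1}=-\infty$. If $T=\infty$, put $\ell_0=+\infty$. If $T<\infty$, fix $\ell_0$ so that $\iota_1z^*\ge\frac34$ on $(-\infty,\ell_0]$. For $t$ near $T$ we have $\iota_jz\ge-\frac12$ on $[\ell_j,\ell_{j-1}]$ and $\iota_jz\le\frac12$ on $[\ell_{j+1},\ell_j]$. The energy bound therefore gives
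$$\int_{\ell_j}^{\ell_{j-1}}(1-\iota_jz)+\int_{\ell_{j+1}}^{\ell_j}(1+\iota_jz)\lesssim1.\tag{4.11}$$
On these intervals, the integrating factors in (2.6) are thus comparable to exact exponentials of rate $k$.

## 5. Modulation equations

Let $k\ge3$ and $N\ge1$. With $\lambda_0=e^{\ell_0}$, define
$$\varepsilon_j=\frac{\lambda_j}{\lambda_{j-1}},\qquad M_j=c_k\frac{\varepsilon_j^k}{\lambda_j^2},\qquad\theta_j=\alpha_j-\alpha_{j-1}-\pi-\iota_j\phi\quad(j\ge2).$$
We also set $\varepsilon_{N+1}=M_{N+1}=0$. Note that $M_1$ is integrable in time: it vanishes if $T=\infty$ and is bounded if $T<\infty$.

**Proposition 5.1.** *After changing $\ell_j$ and $\alpha_j$ by $o(1)$, the parameters are $C^1$ and satisfy*
$$|\ell_1'|+|\alpha_1'|\lesssim M_1+\varepsilon_2^2M_2+n^2,\tag{5.1}$$
$$k\ell_j'+i\alpha_j'=-kM_je^{-i\theta_j}+o(M_j)+O\big(\varepsilon_{j+1}^2M_{j+1}+n^2\big),\qquad2\le j\le N.\tag{5.2}$$

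**Proof.** Fix $j$. After a reflection, which replaces $\phi$ by $-\phi$, we may assume $\iota_j=1$. Write
$$P=\lambda_j^ke^{i\alpha_j},\qquad Q=Q^+_{\lambda_j,\alpha_j},\qquad d=v-Q.$$
All the definitions below are covariant under scaling. So we estimate at a fixed time and assume $\lambda_j=1$ at that time. Then $|P'|\lesssim n$ by (4.6). We abbreviate $\varepsilon_+=\varepsilon_j$ and $\varepsilon_-=\varepsilon_{j+1}$.

*Step 1. Pointwise bounds.* Let
$$\mathfrak b_\pm=\min(1,\varepsilon_\pm^ke^{\pm kx}),\qquad\mathfrak r=|\zeta|+e^{-2|\cdot|}*|\zeta|,\qquad\Omega=\mathfrak b_++\mathfrak b_-+\mathfrak r.$$
Then $\|e^{-x}\mathfrak r\|_2\lesssim n$. We claim that
$$|y|+|d|\lesssim\Omega\quad\text{on }\mathbb R.\tag{5.3}$$
Outside $[\ell_{j+1},\ell_{j-1}]$ this is trivial.

Inside, integrate the equation (2.6) for $Y^-$ backward from $\ell_{j-1}$ to $0$, and forward from $\ell_{j+1}$ to $0$. By (4.11), $|y|\lesssim\mathfrak b_\pm+\mathfrak r$ for $\pm x\ge0$.

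Let $z_Q$ be the third component of $Q$. From $v_x=k(e_3-zv)+y$ and $Q_x=k(e_3-z_QQ)$ we get
$$d\cdot d_x=-\tfrac k2(z+z_Q)|d|^2+d\cdot y.$$
Integrating away from $0$ in both directions gives
$$|d(x)|\lesssim e^{-k|x|}|d(0)|+\Big|\int_0^xe^{-k|x-x'|}|y(x')|\,dx'\Big|.$$
Together with (4.7), this proves (5.3).

Define $\omega(x)=e^{(2-2k)x}$ for $x\ge0$ and $\omega(x)=e^{(2+k)x}$ for $x<0$. Since $k\ge3$, direct integration gives, for each fixed $L$,
$$\begin{aligned}\int e^{-k|x|}\Omega^2&\lesssim\varepsilon_+^k+\varepsilon_-^k+n^2,&\qquad\int_{-\infty}^{\ell_{j-1}-L+1}e^{-k|x|}\Omega^2&\lesssim(e^{-kL}+o(1))\,\varepsilon_+^k+\varepsilon_-^k+n^2,\\ \int\omega\,\Omega&\lesssim\varepsilon_+^k+\varepsilon_-^k+n,&\int e^{2x-2k|x|}\Omega^2&\lesssim\varepsilon_+^{2k-2}+\varepsilon_-^k+n^2.\end{aligned}\tag{5.4}$$
We write $\mathcal N$ for any term of size $o(\varepsilon_+^k)+O(\varepsilon_-^k+n^2)$.

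*Step 2. Projection on the Jacobi fields.* Let $Z_1$ and $Z_2$ be the derivatives of $Q$ with respect to $\operatorname{Re}P$ and $\operatorname{Im}P$. They are orthogonal, and
$$|Z_1|=|Z_2|=\frac{2e^{-kx}}{1+|P|^2e^{-2kx}},\qquad G(P):=\int e^{2x}|Z_1|^2=\frac8{c_k}|P|^{\frac2k-2},\qquad e^{2x}|\nabla_P^2Q|\lesssim\omega.$$
The value of $G$ comes from $\int e^{2x}\operatorname{sech}^2(kx)\,dx=2\pi/(k^2\sin\frac\pi k)$.

Write $Z\cdot\xi=Z_1\cdot\xi+iZ_2\cdot\xi$, and define
$$\Theta=e^{2x}Z\cdot v=e^{2x}Z\cdot d,\qquad\mathcal F=\int e^{2x}Z\cdot v_t.$$
Since $d$ is bounded and tends to $0$ locally uniformly, $\|\Theta\|_1=o(1)$.

Differentiating $Z\cdot Q=0$ in time gives $Z_t\cdot Q=-|Z_1|^2P'$. Hence
$$\Theta_t=e^{2x}Z\cdot v_t-e^{2x}|Z_1|^2P'+O(n\,\omega|d|).\tag{5.5}$$
By (5.4),
$$GP'+\int\Theta_t=\mathcal F+\mathcal N.\tag{5.6}$$

For $l=1,2$ we have $\partial_xZ_l=-k(Z_l\cdot e_3)Q-kz_QZ_l$. We also have $Q\cdot\rho y=-d\cdot\rho y$, $Z_l\cdot v=Z_l\cdot d$ and $|v_x|\lesssim1+|y|$. So (2.5) becomes
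$$e^{2x}Z\cdot v_t=\partial_x(Z\cdot\rho y)+O\big(e^{-k|x|}\Omega^2\big).\tag{5.7}$$
In particular, $|\mathcal F|\lesssim\varepsilon_+^k+\varepsilon_-^k+n^2$.

*Step 3. The interaction with the next larger bubble.* Let $j\ge2$ and $B=\varepsilon_+^ke^{i\alpha_{j-1}}$. Split $\mathcal F$ with the cutoff $\chi_L=\chi(x-\ell_{j-1}+L)$.

By (2.7), the part containing $1-\chi_L$ is at most
$$C(e^L\varepsilon_+)^{k-1}n\le Cn^2+C(e^L\varepsilon_+)^{2k-2}.$$
The last term is $o(\varepsilon_+^k)$ because $k\ge3$.

By (5.7) and (5.4), the part containing $\chi_L$ equals
$$-\int\chi_L'\,Z\cdot\rho y+O\big((e^{-kL}+o(1))\varepsilon_+^k+\varepsilon_-^k+n^2\big).$$
On the support of $\chi_L'$ we have $Z_l=2e^{-kx}(e_l+o(1))$. By (4.5), $v$ is $o(1)$-close there in $H^1$ to the bubble $w=Be^{kx}$. On that bubble,
$$y=-2k\eta=(4kBe^{kx},0)+O(e^{-2kL}).$$
So the last integral equals $8k\rho B+O(e^{-kL}\varepsilon_+^k)+o(\varepsilon_+^k)$. Since $L$ is arbitrary,
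$$\mathcal F=8k\rho B+\mathcal N.\tag{5.8}$$

*Step 4. The corrected parameter.* At each time, solve
$$\partial_x\mathsf P=\frac{\Theta}{G(\mathsf P)},\qquad\mathsf P(-\infty)=P,\qquad\text{and put}\quad\tilde P=\mathsf P(+\infty).$$
Since $\|\Theta\|_1=o(1)$, we have $\mathsf P=P(1+o(1))$ uniformly in $x$. Since $\Theta$ is $C^1$ in time with values in $L^1$, the function $\tilde P$ is $C^1$.

Let $S(x)=\int_x^\infty\Theta_t$ and $\mathcal E=\mathsf P_t+S/G(\mathsf P)$. The terms containing $\Theta_t$ cancel in $\mathcal E_x$. Therefore
$$|\mathcal E_x|\lesssim|\Theta|\,(|\mathcal E|+|S|).$$
Also $\mathcal E(+\infty)=\tilde P'$, while (5.6) gives $\mathcal E(-\infty)=\mathcal F/G(P)+\mathcal N$.

By (5.5), (5.7) and (5.4),
$$|S(x)|\lesssim e^{-k|x|}\Omega(x)+(\varepsilon_+^k+\varepsilon_-^k+n^2)+n\min(1,e^{(2-2k)x}).$$
We have $|\Theta|\lesssim e^{2x-k|x|}\Omega$ and $\|\Theta\|_1=o(1)$. Hence
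$$\int|\Theta||S|\lesssim\int e^{2x-2k|x|}\Omega^2+o(1)(\varepsilon_+^k+\varepsilon_-^k+n^2)+n\int\omega\,\Omega=\mathcal N.$$
Gronwall's lemma in $x$ now gives $\tilde P'=\mathcal F/G(P)+\mathcal N$.

Redefine the parameters by $\tilde P=\lambda_j^ke^{i\alpha_j}$. For $j=1$, the bound on $\mathcal F$ in Step 2 gives (5.1). For $j\ge2$, (5.8) gives
$$\frac{\tilde P'}{\tilde P}=kc_k\,\varepsilon_+^k\,e^{i(\phi+\alpha_{j-1}-\alpha_j)}+\mathcal N.$$
Undoing the scaling, and using $c_k\varepsilon_{j+1}^k/\lambda_j^2=\varepsilon_{j+1}^2M_{j+1}$, we obtain (5.2). $\square$

## 6. Description of the asymptotic dynamics

**Proof of Theorem 1.1.** Assume $N\ge1$. For an interval $I$, let $\Delta_I$ denote the increment over $I$. In the integral estimates below, $o(1)$ is uniform over $I\subset[t,T)$ as $t\to T$.

*Step 1. The smaller bubbles are negligible.* We claim that, for $2\le j\le N$,
$$\int_I\varepsilon_j^2M_j\,dt\le o(1)\Big(1+\int_IM_{j-1}\,dt\Big).\tag{6.1}$$
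For $j\le l\le N$ let $\pi_l=(\lambda_l/\lambda_{j-1})^2=o(1)$, and let $\pi_{N+1}=0$.

We differentiate $\pi_l\cos\theta_l$ using (5.1) and (5.2). The leading terms for the index $l$ contribute
$$-\pi_lM_l\big(2\cos^2\theta_l+k\sin^2\theta_l\big).$$
For the other terms we use $\pi_l\varepsilon_{l+1}^2=\pi_{l+1}$, and $\pi_lM_{l-1}=o(\pi_{l-1}M_{l-1})$ when $l>j$. We obtain
$$(\pi_l\cos\theta_l)'\le-\pi_lM_l+C\pi_{l+1}M_{l+1}+o(1)\Big(\sum_{l'=j}^N\pi_{l'}M_{l'}+M_{j-1}+n^2\Big).$$
With $K=2C+2$, the function $\mathcal L=\sum_{l=j}^NK^l\pi_l\cos\theta_l$ therefore satisfies, near $T$,
$$\mathcal L=o(1),\qquad\mathcal L'\le-\pi_jM_j+o(1)(M_{j-1}+n^2).$$
Since $\pi_j=\varepsilon_j^2$ and $n^2$ is integrable, (6.1) follows.

*Step 2. The largest bubble.* Both $M_1$ and $n^2$ are integrable. By (6.1), so is $\varepsilon_2^2M_2$. By (5.1), $\lambda_1$ converges to some $\lambda_\infty\in(0,\infty)$, and $\alpha_1$ converges to some $\alpha_\infty$.

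If $T<\infty$, this contradicts $\lambda_1=o(\sqrt{T-t})$. So a finite lifespan would force $N=0$, which Lemma B.1 excludes. Hence $T=\infty$. If $N\le1$, the theorem is proved.

*Step 3. The angles.* Let $j\ge2$, and assume inductively that $\lambda_{j-1}$ and $\alpha_{j-1}$ have the asymptotics (1.4). Introduce the time variable $s=\int M_j\,dt$. By (5.2), (6.1) and the convergence of $\alpha_{j-1}$,
$$\Delta_I\theta_j=k\int_I\sin\theta_j\,ds+o(1)(1+\Delta_Is),\qquad\Delta_I\ell_j=-\int_I\cos\theta_j\,ds+o(1)(1+\Delta_Is).\tag{6.2}$$
Since $\lambda_j\to0$, the second relation forces $s\to\infty$.

By Gronwall's lemma, on each late $s$-interval of fixed length, $\theta_j$ is $o(1)$-close to a solution of $\theta_s=k\sin\theta$. Along such solutions $\cos\theta$ is nonincreasing. For any $\epsilon>0$, it tends to $-1$ uniformly over initial values with $\cos\theta\le1-\epsilon$.

Suppose that $\cos\theta_j\le1-\epsilon$ at arbitrarily late times. Iterating over intervals of a fixed large length, we get $\cos\theta_j\le-\frac12$ for all large $s$. Then (6.2) gives $\lambda_j\to\infty$, which is impossible.

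Hence $\cos\theta_j\to1$. That is, $\alpha_j-\alpha_{j-1}\to\pi+\iota_j\phi$ modulo $2\pi$. These are the angles in (1.4).

*Step 4. The scales.* Now (6.2) reads $\Delta_I\ell_j=-\Delta_Is+o(1)(1+\Delta_Is)$. By dominated convergence,
$$\int^s\lambda_j^{2-k}\,ds'=(1+o(1))\,\frac{\lambda_j^{2-k}}{k-2}.$$
By the definition of $s$ and the induction hypothesis, the left side equals
$$c_k\int^t\lambda_{j-1}^{-k}\,dt'=(1+o(1))\,\frac{c_k\,t\,\lambda_{j-1}^{-k}}{k\beta_{j-1}+1}.$$
Since $k\beta_{j-1}+1=(k-2)\beta_j$, we conclude that
$$\lambda_j^{k-2}=(1+o(1))\,\frac{\beta_j\,\lambda_{j-1}^k}{c_k\,t}.$$
This is the formula for $\lambda_j$ in (1.4), up to a factor $1+o(1)$.

Replacing the parameters by their asymptotic values changes each bubble by $o(1)$ in $H^1$. So (4.5) becomes (1.3). $\square$

## 7. Nonexistence of bubble trees for $k=1$

**Proof of Theorem 1.2.** It suffices to show that $N\le1$. Indeed, a finite lifespan implies $N\ge1$ by Lemma B.1, and for $T=\infty$ we have $v(-\infty)=(-1)^Ne_3$.

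Suppose $N\ge2$. After a reflection, $\iota_N=1$.

*Step 1. Rescaling.* Let $t_*\to T$. Rescale and rotate so that $\lambda_{N-1}(t_*)=1$ and $\alpha_{N-1}(t_*)=0$. Let $I$ be the rescaled time interval of length one ending at $t_*$.

By (4.5), both endpoints of $I$ tend to $T$ in the original variables. Hence $\int_In^2\,dt\to0$. By (4.6) and (4.5), uniformly on $I$,
$$v\to Q^-_{1,0}\ \text{ in }H^1_{\rm loc},\qquad\ell:=\ell_N\to-\infty.$$

*Step 2. Bounds between the two smallest bubbles.* We integrate (2.6) using (4.11). For $Y^-$ we integrate forward from $-\infty$ and also backward from $0$. For $Y^+$ we integrate forward from $\ell-1$. On $[\ell-1,-1]$ this gives
$$|Y^-|\lesssim e^xn\,(1+|x-\ell|^{1/2}),\qquad|Y^-|\lesssim\Xi:=e^x(1+|x|^{1/2}n),\qquad|Y^+|\lesssim e^{\ell-x}+e^xn.$$
In particular, $|W|\lesssim e^{\ell-x}+\Xi$ and $|y|\lesssim\Xi+|\zeta|$.

*Step 3. The flux identity.* Fix a large $L$. Define
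$$\chi_*=\chi(x+L)\big(1-\chi(x-\ell)\big),\qquad\Pi(t)=\int\chi_*\,e^xW\,dx.$$
Apply (2.5) with $Z=e^{-x}e_1$ and $Z=e^{-x}e_2$. On the support of $\chi_*$ we have $1-z\lesssim|W|$. So the second term of (2.5) is $O(e^{-x}(|W||y|+|y|^2))$. By Step 2, its integral against $\chi_*$ is at most a constant times
$$\int_{\ell-1}^{-1}e^{\ell-2x}|y|+\int_{-\infty}^{-L+1}e^{-x}(\Xi^2+|\zeta|^2)\lesssim n+n^2+Le^{-L}(1+n^2).$$

The $x$-derivative of the inner cutoff contributes $O(\int_{|x-\ell|\le1}e^{-x}|y|)=O(n)$. Its time derivative contributes $O(|\lambda_N'|)=O(n)$.

At the outer cutoff, $v$ converges to $Q^-_{1,0}$, on which $y=(4e^x,0)+O(e^{2x})$. This cutoff therefore contributes $4\rho+O(e^{-L})+o(1)$. Integrating over $I$, we find
$$\Delta_I\Pi=4\rho+O(Le^{-L})+o(1).$$

On the other hand, $\Pi(t)$ converges uniformly on $I$ to the constant $\int\chi(x+L)e^x\operatorname{sech}x\,dx$. So $\Delta_I\Pi\to0$. Since $|\rho|=1$, this is a contradiction for large $L$. $\square$

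## Appendix A. Linear estimates

**Lemma A.1.** *Let $l\ge1$, $|\rho|=1$ and $\operatorname{Re}\rho\ge0$. With spatial norms taken with respect to $r\,dr$, and $t\in(0,\infty)$,*
$$\|r^{-1}e^{\rho t\Delta_l}f\|_{L^2_tL^2}+\|r^{1/2}e^{\rho t\Delta_l}f\|_{L^4_tL^\infty}\lesssim\|f\|_{L^2}.$$

These are Kato smoothing and the weighted Strichartz estimate of [KTV].

**Proof.** For $\operatorname{Re}\rho>0$, the first bound follows from the $L^2$ energy identity. For $\rho=\pm i$, apply the Hankel transform and Plancherel's theorem in $t$, and use $\int_0^\infty J_l(r\xi)^2\,dr/r=1/(2l)$.

For $\operatorname{Re}\varsigma\ge0$, the kernel of $e^{\varsigma\Delta_l}$ is
$$(2\varsigma)^{-1}e^{-(r^2+r'^2)/4\varsigma}\,I_l(rr'/2\varsigma).$$
It is $O(|\varsigma|^{-1/2}(rr')^{-1/2})$, because $|I_l(\xi)|\lesssim|\xi|^{-1/2}e^{\operatorname{Re}\xi}$ for $\operatorname{Re}\xi\ge0$. In the $TT^*$ argument one has $\varsigma=\rho t+\bar\rho s$, and $|\varsigma|\ge|t-s|$. The Hardy–Littlewood–Sobolev inequality gives the second bound. $\square$

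## Appendix B. A continuation criterion

**Lemma B.1.** *If $T<\infty$ and $N=0$ in Proposition 4.2, then $\|\nabla u(t)\|_{H^2}$ is bounded on $[0,T)$. Hence the solution is not maximal.*

**Proof.** In this proof, unweighted spacetime norms are taken on $[0,T)\times\mathbb R^2$.

*Step 1. $\nabla u\in L^4_tL^4$.* First we show $\psi\in L^4_tL^4$. If $\rho_2>0$, this follows from $\int e^{-2x}|\zeta|^4dx\lesssim n^2$. If $\rho_2=0$, it follows from (4.3), Lemma A.1, the usual Strichartz estimate and the Christ–Kiselev lemma [CK]. That lemma applies since the time exponents $2$ and $4/3$ are smaller than $4$.

Since $v(t)\to v^*$ in $H^1$, there is $x_0$ such that $|z|\ge\frac34$ for all $x\le x_0$ and $t<T$. In (2.6), integrate one of $Y^\pm$ forward from $-\infty$ and the other backward from $x_0$, each in its stable direction. Since $\frac34k>\frac12$, Young's inequality gives
$$\int e^{-2x}|Y^\pm|^4\,dx\lesssim1+\int e^{-2x}|\zeta|^4\,dx.$$
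Hence $\nabla u\in L^4_tL^4$. Also $A\in L^2_tL^2$, by (4.1) if $\rho_2>0$ and by (4.2) if $\rho_2=0$.

*Step 2. Second derivatives.* By (2.3), the frame component $\mathcal T=e^{-2x}\sigma$ of $\tau$ satisfies
$$|\mathcal T_t-\rho\Delta_k\mathcal T|\lesssim(|\nabla u|^2+|A|)\,|\mathcal T|.$$
The coefficient on the right lies in $L^2_tL^2$. The $L^4$ Strichartz estimates hold for all $\operatorname{Re}\rho\ge0$. Applying them on finitely many subintervals gives $\tau\in L^\infty_tL^2\cap L^4_tL^4$.

The family $\{\nabla u(t)\}$ is precompact in $L^2(\mathbb R^2)$. Ladyzhenskaya's inequality, applied to $(|\nabla u|-R)_+$ with $R$ large, gives
$$\|\nabla u\|_{L^4}^2\le\tfrac12\|\Delta u\|_{L^2}+C.$$
Since $\Delta u=\tau-|\nabla u|^2u$, we obtain in turn $\nabla u\in L^\infty_tH^1$, $\nabla^2u\in L^4_tL^4$ and $\nabla u\in L^4_tL^\infty$.

*Step 3. Third derivatives.* Let $D$ be the covariant derivative along $u$. Commuting derivatives in (1.1) gives
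$$D_tD_j\tau=\rho\sum_lD_lD_lD_j\tau+O\big(|\nabla u|^2|D\tau|+|\nabla u||\nabla^2u||\tau|\big).$$
Therefore
$$\frac d{dt}\|D\tau\|_{L^2}\lesssim\|\nabla u\|_{L^\infty}^2\|D\tau\|_{L^2}+\|\nabla u\|_{L^\infty}\|\nabla^2u\|_{L^4}\|\tau\|_{L^4}.$$
By Step 2 and Gronwall's lemma, $\|D\tau\|_{L^2}$ is bounded. It follows that
$$\|\nabla^3u\|_{L^2}\lesssim1+\|\nabla u\|_{L^\infty}\lesssim1+\|\nabla^3u\|_{L^2}^{1/2},$$
which completes the proof. $\square$

## References

[BIKT] I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru, Equivariant Schrödinger maps in two spatial dimensions, *Duke Math. J.* 162 (2013).

[BPT] I. Bejenaru, M. Pillai, D. Tataru, Near soliton evolution for 2-equivariant Schrödinger maps in two space dimensions, arXiv:2408.16973.

[BT] I. Bejenaru, D. Tataru, Near soliton evolution for equivariant Schrödinger maps in two spatial dimensions, *Mem. Amer. Math. Soc.* 228 (2014).

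[BW] J. B. van den Berg, J. F. Williams, (In-)stability of singular equivariant solutions to the Landau–Lifshitz–Gilbert equation, *European J. Appl. Math.* 24 (2013).

[CH] P. Chung, D. Han, Nonscattering relative solitary waves below $4\pi$ for two-dimensional Schrödinger maps, arXiv:2612.05966.

[CK] M. Christ, A. Kiselev, Maximal functions associated to filtrations, *J. Funct. Anal.* 179 (2001).

[CSU] N.-H. Chang, J. Shatah, K. Uhlenbeck, Schrödinger maps, *Comm. Pure Appl. Math.* 53 (2000).

[GK] S. Gustafson, E. Koo, Global well-posedness for 2D radial Schrödinger maps into the sphere, arXiv:1105.5659.

[GKT] S. Gustafson, K. Kang, T.-P. Tsai, Asymptotic stability of harmonic maps under the Schrödinger flow, *Duke Math. J.* 145 (2008).

[GNT] S. Gustafson, K. Nakanishi, T.-P. Tsai, Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau–Lifshitz, and Schrödinger maps on $\mathbb R^2$, *Comm. Math. Phys.* 300 (2010).

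[HKV] B. Harrop-Griffiths, R. Killip, M. Vişan, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$, *Forum Math. Pi* 12 (2024).

[JK] U. Jeong, T. Kim, Classification for the 2-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension 6, arXiv:2609.27683.

[JL] J. Jendrej, A. Lawrie, Bubble decomposition for the harmonic map heat flow in the equivariant case, *Calc. Var. PDE* 62 (2023).

[JXYZ] J. Jendrej, J. Xu, X. Yuan, L. Zhao, Quantized slow blowup dynamics for the energy-critical Schrödinger map flow, arXiv:2610.20313.

[KM] K. Kim, F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flow and radial nonlinear heat equation, *Comm. Pure Appl. Math.* 78 (2025).

[KTV] R. Killip, T. Tao, M. Vişan, The cubic nonlinear Schrödinger equation in two dimensions with radial data, *J. Eur. Math. Soc.* 11 (2009).

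[Mc] H. McGahagan, An approximation scheme for Schrödinger maps, *Comm. PDE* 32 (2007).

[MRR] F. Merle, P. Raphaël, I. Rodnianski, Blowup dynamics for smooth data equivariant solutions to the critical Schrödinger map problem, *Invent. Math.* 193 (2013).

[NS] K. Nakamura, T. Sasada, Gauge equivalence between one-dimensional Heisenberg ferromagnets with single-site anisotropy and nonlinear Schrödinger equations, *J. Phys. C* 15 (1982).

[P] G. Perelman, Blow up dynamics for equivariant critical Schrödinger maps, *Comm. Math. Phys.* 330 (2014).

[S] A. Soffer, Monotonic local decay estimates, preprint (2011).

[SSB] P.-L. Sulem, C. Sulem, C. Bardos, On the continuous limit for a system of classical spins, *Comm. Math. Phys.* 107 (1986).

[vdH] R. van der Hout, On the nonexistence of finite time bubble trees in symmetric harmonic map heat flows from the disk to the 2-sphere, *J. Differential Equations* 192 (2003).

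[We] X. Wei, Non-scattering Schrödinger maps below the harmonic-map energy, arXiv:2612.00980.

[WZZ] J. Wei, Q. Zhang, Y. Zhou, Finite-time singularity formations for the Landau–Lifshitz–Gilbert equation in dimension two, preprint (2022).

[XZ] J. Xu, L. Zhao, Blowup dynamics for smooth equivariant solutions to energy critical Landau–Lifschitz flow, arXiv preprint (2020).

[Y] Y. Yin, Construction of infinite time bubble tower solutions for energy critical equivariant Schrödinger maps, arXiv:2610.05075.

[ZT] V. E. Zakharov, L. A. Takhtadzhyan, Equivalence of the nonlinear Schrödinger equation and the equation of a Heisenberg ferromagnet, *Theoret. Math. Phys.* 38 (1979).
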